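\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Commensurators of Arbitrary Lattices]{The Normal Subgroup Theorem for \\ Commensurators of Arbitrary Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the normal subgroup theorem of Creutz and Shalom for dense commensurators of all lattices in compactly generated groups, assuming neither finite generation nor integrability, and extend it to invariant random subgroups without property (T). Compact generation of the ambient group cannot be dropped. The proof rests on a criterion for an invariant random subgroup of a product to have finite covolume. The same method proves the Stuck--Zimmer conjecture, and shows that irreducible lattices in products of compactly generated groups are finitely generated.
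\end{abstract}

\maketitle

\section{Introduction}

Margulis proved his normal subgroup theorem by showing separately that a quotient of a higher rank lattice is amenable and that it has property (T) \cite{Ma79}. This strategy was carried to irreducible lattices in products of locally compact groups by Shalom \cite{Sha00} and Bader--Shalom \cite{BS06}, and to dense commensurators of lattices by Creutz--Shalom \cite{CS14}. In both settings the amenability argument works for every lattice. Property (T), however, is obtained by inducing cocycles, which requires the lattice to be finitely generated and square integrable. This excludes, for instance, every non-uniform tree lattice.

The purpose of this paper is to remove both requirements. All locally compact groups below are second countable. Our main result is the following.

\begin{theorem}\label{T:main}
Let $G$ be a compactly generated locally compact group which is not a compact extension of an abelian group. Let $\Gamma<G$ be any lattice, and let $\Lambda<G$ be a dense subgroup containing and commensurating $\Gamma$. The following are equivalent:
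\begin{enumerate}
\item[(a)] every closed normal non-cocompact subgroup of $G$ meets $\Lambda$ in a finite set;
\item[(b)] every infinite normal subgroup of $\Lambda$ contains a finite index subgroup of $\Gamma$.
\end{enumerate}
\end{theorem}

For $\Gamma$ finitely generated and square integrable this is \cite[Theorem 3.1]{CS14}. For countable $\Lambda$, \cite[Proposition 4.1]{CS14} turns (b) into a bijection between the commensurability classes of infinite normal subgroups of $\Lambda$ and those of open normal subgroups of its relative profinite completion. That bijection therefore also holds for all lattices.

Neither of the two assumptions on $G$ can be omitted. Compact extensions of abelian groups are ruled out by an example in \cite[Section 1]{CS14}. In Section~\ref{S:example} we show that the theorem fails without compact generation, even when $\Gamma$ is cocompact.

\subsection{Dense Commensurators}

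An \emph{invariant random subgroup} (IRS) of a locally compact group $L$ is a random closed subgroup whose law, a probability measure on the Chabauty space $\Sub(L)$, is conjugation invariant. Normal subgroups and stabilizers of probability preserving actions are examples. Theorem~\ref{T:main} has a counterpart at this level.

\begin{theorem}\label{T:irs}
Let $G$ be a compactly generated locally compact group with no cocompact abelian subgroup, let $\Gamma<G$ be any lattice, and let $\Lambda<G$ be a countable dense subgroup containing and commensurating $\Gamma$. Suppose that every IRS of $G$ almost surely is cocompact or meets $\Lambda$ in a finite set. Then every IRS of $\Lambda$ almost surely is finite or contains a finite index subgroup of $\Gamma$.
\end{theorem}

Creutz and Peterson \cite{CP17} reached this conclusion for groups $G$ having both the Howe--Moore property and property (T). Without (T) they obtained only amenability of the orbit relation of $\Gamma$. Trees are a basic case in which (T) fails.

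\begin{corollary}\label{C:tree}
Let $\cT$ be a regular tree of finite degree at least $3$, let $\Gamma<\Aut(\cT)$ be any lattice, and let $\Lambda<\Aut(\cT)$ be a countable dense subgroup containing and commensurating $\Gamma$. Then in every ergodic probability preserving action of $\Lambda$, either the action is essentially free or almost all $\Gamma$-orbits are finite.
\end{corollary}

Uniform tree lattices have dense commensurators \cite{Li94}, and so do many non-uniform ones \cite{AR}. The conclusion cannot be strengthened to finiteness of the $\Lambda$-orbits, since the commensurator of a uniform tree lattice has infinite abelian quotients \cite{LB26}.

\subsection{Irreducible Lattices and Actions of Products}\label{S:products}

Let $L=G_1\times\dots\times G_k$, where $k\geq2$ and each $G_i$ is locally compact and compactly generated. For a closed subgroup $S<L$ put $M_i(S)=\overline{\pr_i(S)}$. We call $S$ \emph{full} if
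\begin{itemize}
\item each $M_i(S)$ is cocompact in $G_i$, and
\item no non-zero continuous homomorphism $\prod_iM_i(S)\to\R$ vanishes on $S$.
\end{itemize}
This property is conjugation invariant. The results above are deduced from the following one.

\begin{theorem}[The Covolume Theorem]\label{T:covol}
An IRS of $L$ which is almost surely full has finite covolume almost surely.
\end{theorem}

Call a lattice in $L$ \emph{irreducible} if its projection to each $G_i$ is dense, and an action of $L$ \emph{irreducible} if each $G_i$ acts ergodically.

\begin{theorem}\label{T:lattice}
Let $\Lambda<L$ be any irreducible lattice.
\begin{enumerate}
\item[(i)] $\Lambda$ is finitely generated.
\item[(ii)] A normal subgroup of $\Lambda$ has finite index if and only if it is full.
\item[(iii)] Suppose that $k=2$, that both $G_i$ are non-discrete and have all their non-trivial closed normal subgroups cocompact, and that $G_1$ is not a compact extension of an abelian group. Then every non-trivial normal subgroup of $\Lambda$ has finite index.
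\end{enumerate}
\end{theorem}

Part (iii) is the normal subgroup theorem of \cite{BS06} with the integrability assumption removed. Finite generation has been studied for particular families of products, see \cite{CM12,TW}.

\begin{theorem}\label{T:SZ}
If each $G_i$ is topologically simple and non-abelian, then every irreducible probability preserving action of $L$ on a standard probability space is essentially free or essentially transitive.
\end{theorem}

For connected center-free simple Lie groups $G_i$ this is the Stuck--Zimmer conjecture. It was proved under property (T) in \cite{SZ94}, and when one factor has (T) in \cite{Cr17,HT16}; products of general Kazhdan groups are treated in \cite{BS06}. Bader, Gelander and Levit \cite{BGL} proved it under a stronger irreducibility assumption. Recently Machado and Yifrach \cite{MY} settled it for actions of irreducible lattices in real semisimple groups (the non-uniform case is in \cite{DGGHL}), and for groups with a factor locally isomorphic to $\mathrm{SL}_2(\R)$.

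\subsection{On the Approach}

The Covolume Theorem has two independent halves. The amenability half produces almost invariant vectors in $L^2(L/S)$. It is a martingale version of the boundary arguments of \cite{Ma79,BS06}, combined with the passage from the Liouville property to amenability studied by Kaimanovich \cite{Ka05}.

The other half rules such vectors out when $L/S$ has infinite volume. The idea of playing the factors against each other is due to Margulis \cite{Ma79}. The closest result is the spectral gap theorem of \cite{BGL}, in which the stabilizers and \emph{all} their limits must project densely to a factor. In \cite{MY} that uniformity is replaced by a local spectral gap. Here we need only that a definite portion of the mass of the vectors lies over well-behaved stabilizers.

The new step is to study a solution $\varphi$ of the Poisson equation $\Delta\varphi\approx\xi$ in place of the almost invariant vector $\xi$. There is no control on the norm of $\varphi$. However, its derivative along one factor has bounded energy along the other factors, and is almost harmonic along them. A truncation argument, modelled on the classical proof that harmonic functions of finite energy on a space of finite volume are constant, makes the mixed derivatives of $\varphi$ vanish in the limit. Fullness then makes $\varphi$ locally constant in the limit, which contradicts the equation.

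\section{Full Subgroups and Almost Invariant Vectors}\label{S:gap}

Let $L$ be as in Section~\ref{S:products}. Write $G_i'$ for the product of the factors other than $G_i$, and decompose $x\in L$ as $x=x_ix_i'$ accordingly. Haar measures are left Haar measures.

Fix a compact symmetric generating neighbourhood $K_i$ of $e$ in $G_i$. Let $\mu_i=\eta_i*\eta_i$, where $\eta_i$ is a symmetric probability measure on $G_i$ whose density is continuous, compactly supported and positive on $K_i^2$. Put $\mu=\prod_j\mu_j$ and $\mu_i'=\prod_{j\neq i}\mu_j$. For a real function $f$ on an $L$-space, such as $L$ itself with left multiplication, set
\begin{gather*}
D_gf(y)=f(gy)-f(y),\qquad P_if(y)=\int f(gy)\,d\mu_i(g),\\
P=\prod_jP_j,\qquad \Delta=I-P,\qquad \Delta_i'=I-\prod_{j\neq i}P_j .
\end{gather*}
Since $K_i$ generates $G_i$, we have the maximum principle: a continuous function $f$ on $G_i$ which satisfies $P_if=f$ and attains its maximum is constant.

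On the $L^2$ space of an invariant measure, the $P_i$ are commuting self-adjoint operators with $0\leq P_i\leq I$. Hence $0\leq\Delta_i'\leq\Delta\leq I$. Moreover, for $g$ in a compact subset of $L$ and $h$ in a compact subset of $G_i'$,
\begin{equation}\label{E:grad}
\|D_gf\|\leq c\,\|\Delta^{1/2}f\|,\qquad \|D_hf\|\leq c\,\|(\Delta_i')^{1/2}f\| .
\end{equation}
Here and below, $c$ denotes constants depending only on the compact sets involved. To see \eqref{E:grad}, note that $2\|\Delta^{1/2}f\|^2=\int\|D_af\|^2d\mu(a)$. For $g\in K=\prod K_i$, average the inequality $\|D_gf\|\leq\|D_{ga}f\|+\|D_af\|$ over $a\in K$. The general case follows from the subadditivity of $g\mapsto\|D_gf\|$. The proof for $h$ is the same.

\subsection{Functions Invariant Under a Full Subgroup}

\begin{lemma}\label{L:additive}
Let $S<L$ be full, and let $\psi:L\to\R$ be continuous and right $S$-invariant. Suppose that $\Delta\psi$ is constant, and that $D_hD_g\psi=0$ for all $i$, $g\in G_i$ and $h\in G_i'$. Then $\psi$ is constant.
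\end{lemma}

\begin{proof}
Assume $\psi(e)=0$. As the mixed differences vanish, $\psi(x)=\sum_i\psi_i(x_i)$ with $\psi_i=\psi|_{G_i}$. For $s\in S$ we have $\sum_i(\psi_i(x_is_i)-\psi_i(x_i))=0$ for all $x$, so each term is independent of $x_i$. By continuity,
\[
\psi_i(gm)=\psi_i(g)+\psi_i(m)\qquad(g\in G_i,\ m\in M_i(S)).
\]
Thus $\psi$ restricts to a homomorphism on $\prod M_i(S)$ vanishing on $S$. This restriction is zero by fullness, so $\psi_i$ descends to the compact space $G_i/M_i(S)$.

Since $\Delta\psi(x)=\sum_i(\psi_i-P_i\psi_i)(x_i)$ is constant, each $\psi_i-P_i\psi_i$ is constant. This constant is non-negative at a maximum of $\psi_i$ and non-positive at a minimum. Hence it is zero, and the maximum principle applies.
\end{proof}

We need an approximate version. Let $T(t)=t/\sqrt{1+t^2}$, a bounded, strictly increasing, $1$-Lipschitz function. For $C\subset L$ compact and $f\in L^2_\loc(L)$ define
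\begin{align*}
\cA_C(f)&=\sum_i\int_C\int_C|D_{z_i}D_{z_i'}f(x)|^2\,dz\,dx,\\
\cB_C(f)&=\int_C|\Delta f(x)-1|^2\,dx,\\
\cQ_C(f)&=\sum_i\int_C\iint D_hD_gf(x)\cdot D_h(T\circ D_gf)(x)\,d\mu_i'(h)\,d\mu_i(g)\,dx .
\end{align*}
The last integrand is non-negative, and vanishes only where $D_hD_gf(x)=0$.

Say that closed subgroups $S_n$ \emph{approximate} $S$ if every element of $S$ is a limit of elements $s_n\in S_n$. This holds if $S_n\to S$ in $\Sub(L)$.

\begin{lemma}\label{L:local}
Suppose that $S_n$ approximate a full subgroup $S$. Then there is no sequence of right $S_n$-invariant functions $f_n\in L^2_\loc(L)$ such that, for every compact $C$,
\[
\sup_n\cA_C(f_n)<\infty,\qquad \cB_C(f_n)\to0,\qquad \cQ_C(f_n)\to0 .
\]
\end{lemma}

\begin{proof}
Suppose that $f_n$ is such a sequence. The functions $u_n=Pf_n$ are continuous and right $S_n$-invariant, and $\varepsilon_n=f_n-u_n-1$ tends to $0$ in $L^2_\loc$.

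\emph{Step 1: mixed differences.} Put
\[
R_if(x,y)=f(x)-f(y_ix_i')-f(x_iy_i')+f(y),
\]
so that $R_if(x,zx)=D_{z_i}D_{z_i'}f(x)$. The bound on $\cA_C$ says that $R_if_n$ is bounded in $L^2_\loc(L\times L)$. Since $\mu$ is a product measure,
\[
R_iu_n(x,y)=\iint R_if_n(ax,by)\,d\mu(a)\,d\mu(b).
\]
The density of $\mu$ is bounded and compactly supported, so Cauchy--Schwarz gives
\begin{equation}\label{E:mixed}
|D_hD_gu_n(x)|\leq c
\end{equation}
for all $n$, and for $x\in L$, $g\in G_i$, $h\in G_i'$ in given compact sets.

\emph{Step 2: normalization.} Choose open relatively compact sets $O_i\subset G_i$ with $G_i=O_i\,\pr_i(S)$, and put $W_i=\overline{O_i}K_i$. Define
\[
t_n=1+\max\Big\{|u_n(x)-u_n(e)|:x\in\bigcup_iK_iW_i\Big\},\qquad v_n=\frac{u_n-u_n(e)}{t_n}.
\]
We claim that the $v_n$ are uniformly bounded on compact sets.

Given a compact $C$, finitely many sets $O_i\,\pr_i(s)$ with $s\in S$ cover $\pr_i(C)$. Replace each such $s$ by a nearby element of $S_n$. We find that for large $n$ every $x\in C$ can be written $x=hws$, with $s\in S_n$, $w\in W_i$, and $h$ in a compact subset of $G_i'$ independent of $n$. For $g\in K_i$, \eqref{E:mixed} now gives
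\[
|D_gu_n(x)|=|D_gu_n(hw)|\leq|D_gu_n(w)|+|D_hD_gu_n(w)|\leq2t_n+c .
\]
The elements of a compact set are words of bounded length in $\bigcup K_i$, so the claim follows.

\emph{Step 3: the limit.} We have $v_n=Pv_n+(1+P\varepsilon_n)/t_n$. The functions $Pv_n$ are equicontinuous on compact sets, and $P\varepsilon_n\to0$ locally uniformly. After passing to a subsequence, $1/t_n\to\tau\in[0,1]$ and $v_n$ converges locally uniformly to a continuous function $\psi$. This function is right $S$-invariant, and satisfies $\psi(e)=0$ and $\Delta\psi=\tau$.

If $\tau=0$, then $\max|\psi|=1$ on $\bigcup K_iW_i$, so $\psi$ is not constant. Its mixed differences vanish by \eqref{E:mixed}. This contradicts Lemma~\ref{L:additive}.

If $\tau>0$, then $\psi$ is not constant because $\Delta\psi\neq0$. Moreover,
\[
f_n-u_n(e)-1=t_nv_n+\varepsilon_n\longrightarrow\psi/\tau\quad\text{in }L^2_\loc .
\]
The functional $\cQ_C$ ignores additive constants and is continuous on $L^2_\loc$, since $T$ is Lipschitz. Hence $\cQ_C(\psi/\tau)=0$ for every $C$. By continuity, $D_hD_g\psi=0$ for all $g\in K_i$ and $h\in\prod_{j\neq i}K_j$. These sets generate $G_i$ and $G_i'$, so the same holds for all $g\in G_i$ and $h\in G_i'$. Again this contradicts Lemma~\ref{L:additive}.
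\end{proof}

\subsection{The Spectral Gap Theorem}

\begin{theorem}\label{T:gap}
Let $Y_n$ be homogeneous spaces of $L$, each carrying an infinite invariant Radon measure. Let $\xi_n\in L^2(Y_n)$ be non-negative unit vectors with $\langle\Delta\xi_n,\xi_n\rangle\to0$, and let $Z_n\subset Y_n$ be Borel sets with $\int_{Z_n}\xi_n^2\geq\delta>0$. Then there are points $y_n\in Z_n$ such that no subsequence of the stabilizers $L_{y_n}$ approximates a full subgroup.
\end{theorem}

\begin{proof}
By \eqref{E:grad}, a vector in the kernel of $\Delta$ is $L$-invariant, hence constant, hence zero. So the self-adjoint operator $\Delta$ has dense range in $L^2(Y_n)$. Choose $\varphi_n\in L^2(Y_n)$ with
\[
\|\Delta\varphi_n-\xi_n\|\leq1/n,
\]
and fix Borel representatives. We drop the index $n$ from $\varphi_n$, $\xi_n$ and $Y_n$.

Let $x\in L$, $g\in G_i$ and $h\in G_i'$ range over given compact sets, and put $u=D_g\varphi$. The operator $D_g$ commutes with $\Delta_i'$. So \eqref{E:grad} and the spectral theorem give, uniformly in $x$, $g$ and $h$,
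\begin{align}
\|D_x\xi\|&\to0,\label{E:a}\\
\|D_hu\|&\leq c\,\|\Delta^{1/2}(\Delta_i')^{1/2}\varphi\|\leq c\,\|\Delta\varphi\|\leq2c,\label{E:b}\\
\|\Delta_i'u\|&\leq c\,\|\Delta^{1/2}\Delta_i'\varphi\|\leq c\,\|\Delta^{1/2}\Delta\varphi\|\leq c\,(\|\Delta^{1/2}\xi\|+1/n)\to0 .\label{E:c}
\end{align}

Choose $y\in Y$ at random with density $\xi^2$, and define
\[
f_{n,y}(x)=\varphi(xy)/\xi(y)\qquad(x\in L).
\]
This function is right $L_y$-invariant, and by Fubini it almost surely lies in $L^2_\loc(L)$. We estimate the expectations of the three functionals. By \eqref{E:b} and \eqref{E:a},
\begin{align*}
\E\,\cA_C(f_{n,y})&\leq\sum_i\int_C\int_C\|D_{z_i}D_{z_i'}\varphi\|^2\,dz\,dx\leq c,\\
\E\,\cB_C(f_{n,y})&\leq2\int_C\big(\|\Delta\varphi-\xi\|^2+\|D_x\xi\|^2\big)\,dx\to0 .
\end{align*}

For the third functional put $\Psi(t,r)=rT(t/r)=tr/\sqrt{r^2+t^2}$ for $r>0$, and $\Psi(t,0)=0$. Then $|\Psi(t,r)|\leq r$. Also $\Psi$ is $1$-Lipschitz in $r$, because $\partial_r\Psi=t^3(r^2+t^2)^{-3/2}$. For fixed $i,x,g,h$, the expectation of the integrand of $\cQ_C(f_{n,y})$ is
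\[
J(x,g,h)=\int_YD_hu(xy)\,\big[\Psi(u(hxy),\xi(y))-\Psi(u(xy),\xi(y))\big]\,dy .
\]
Let $w(y)=\Psi(u(y),\xi(y))$, so that $\|w\|\leq\|\xi\|=1$. The bracket differs from $D_hw(xy)$ by at most $|D_{hx}\xi(y)|+|D_x\xi(y)|$. Therefore
\[
J(x,g,h)\leq\langle D_hu,D_hw\rangle+\|D_hu\|\,\big(\|D_{hx}\xi\|+\|D_x\xi\|\big).
\]
The last term tends to $0$ uniformly, by \eqref{E:a} and \eqref{E:b}. For the first, the symmetry of $\mu_i'$ and \eqref{E:c} give
\[
\int\langle D_hu,D_hw\rangle\,d\mu_i'(h)=2\langle\Delta_i'u,w\rangle\leq2\|\Delta_i'u\|\to0 .
\]
Hence $\E\,\cQ_C(f_{n,y})\to0$.

Let $\Phi_1,\Phi_2,\dots$ enumerate the non-negative functionals $\cA_C,\cB_C,\cQ_C$, as $C$ runs through an exhaustion of $L$ by compact neighbourhoods of $e$. Put $a_{n,l}=1/n+\E\,\Phi_l(f_{n,y})$. The random variable $\sum_l2^{-l}\Phi_l(f_{n,y})/a_{n,l}$ has mean at most $1$, and $y\in Z_n$ with probability at least $\delta$. So there is a point $y_n\in Z_n$ with $\xi_n(y_n)>0$ and $f_{n,y_n}\in L^2_\loc$ for which
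\[
\Phi_l(f_{n,y_n})\leq2^{l+1}a_{n,l}/\delta\qquad\text{for all }l .
\]
Every subsequence of $f_{n,y_n}$ satisfies the three conditions displayed in Lemma~\ref{L:local}, and the theorem follows from that lemma.
\end{proof}

\section{Proof of the Main Theorem}

Theorems~\ref{T:main} and~\ref{T:irs} both reduce to the next statement. We first make these reductions, then derive the statement from the Covolume Theorem, and finally prove the latter.

\begin{proposition}[Reduction]\label{P:red}
Let $\Gamma$ be a lattice in a compactly generated locally compact group $G$, and let $\Lambda<G$ be a countable subgroup containing and commensurating $\Gamma$. Let $\Theta$ be an IRS of $\Lambda$ such that $\overline{[\Theta,\Theta]}$ is almost surely cocompact in $G$. Then $[\Gamma:\Gamma\cap\Theta]<\infty$ almost surely.
\end{proposition}

We use two standard facts; the second is \cite[Lemma 3.3]{CS14}.

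\begin{lemma}\label{L:std}
Let $G$ be a compactly generated locally compact group, and let $D<G$ have cocompact closure.
\begin{enumerate}
\item[(i)] Some finitely generated subgroup of $D$ has cocompact closure.
\item[(ii)] If $[D,D]$ is finite, then the center of $\overline D$ is cocompact in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $G=OD$ with $O$ open and relatively compact, and let $K\supset O$ be a compact symmetric generating set. There is a finite $F\subset D$ with $K^2\subset OF$. By induction $K^n\subset K\langle F\rangle$ for all $n$.

(ii) The closed cocompact subgroup $M=\overline D$ has a compact generating set $K$. Its commutator map is continuous and takes values in the finite group $[D,D]$. So some neighbourhood of $e$ in $M$ commutes with $K$, and $Z(M)$ is open in $M$. Hence $M$ is generated by $Z(M)$ and finitely many further elements. Each of these has a finite conjugacy class, so $Z(M)$ has finite index in $M$.
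\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} assuming Proposition~\ref{P:red}]
Assume (a), and let $N\lhd\Lambda$ be infinite. Then $\overline N$ is normal in $G$, hence cocompact. If $[N,N]$ were finite, the center of $\overline N$ would be a cocompact abelian normal subgroup of $G$, contrary to assumption. So $[N,N]$ is infinite, and (a) shows that its closure is cocompact.

Let $\Lambda'$ be generated by $\Gamma$ and a countable dense subset of $N$. Proposition~\ref{P:red}, applied to $\Lambda'$ and the constant IRS $N\cap\Lambda'$, gives (b).

Conversely, assume (b), and let $M\lhd G$ be closed with $M\cap\Lambda$ infinite. Then $M$ contains a lattice of $G$, so $G/M$ has finite Haar measure and is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:irs} assuming Proposition~\ref{P:red}]
After conditioning, we may assume that the given IRS $\Theta$ is almost surely infinite. The laws of $\overline\Theta$ and $\overline{[\Theta,\Theta]}$ are invariant under the dense subgroup $\Lambda$, so both are IRSs of $G$. By hypothesis $\overline\Theta$ is cocompact. Lemma~\ref{L:std}(ii) then shows that $[\Theta,\Theta]$ is infinite, so its closure is cocompact too. Now apply Proposition~\ref{P:red}.
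\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:red} assuming Theorem~\ref{T:covol}]
Let $\theta:\Lambda\to H$ be the relative profinite completion, that is, $H$ is the closure of the image of $\Lambda$ in $\Sym(\Lambda/\Gamma)$; see \cite{SW13}. The stabilizer $V<H$ of the trivial coset is compact and open, and $\theta^{-1}(V)=\Gamma$. Embed $\Lambda$ diagonally in $G\times H$. If $\Omega$ is a Borel fundamental domain for $G/\Gamma$, then $\Omega\times V$ is one for $(G\times H)/\Lambda$, and $\Lambda$ is a lattice in $G\times H$.

Choose $x\in\Omega\times V$ according to normalized Haar measure, independently of $\Theta$. Then $S=x\Theta x^{-1}$ is an IRS of $G\times H$. Since $x$ normalizes $G\times V$,
\begin{equation}\label{E:slice}
S\cap(G\times V)=x(\Theta\cap\Gamma)x^{-1}.
\end{equation}

Disintegrate the law of $S$ over the equivariant Borel map $S\mapsto M=\overline{\pr_H(S)}$. The family of conditional measures $\nu_M$ is equivariant almost everywhere. By \cite[Proposition B.5]{Zi84}, it agrees almost everywhere with a family that is strictly equivariant on an invariant conull set. As $G\times M$ fixes the point $M\in\Sub(H)$, it preserves $\nu_M$. Fix a typical $M$, and let $S$ have law $\nu_M$.

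Write $M$ as an increasing union of compactly generated open subgroups $H_j$ containing $V\cap M$. Then $S_j=S\cap(G\times H_j)$ is an IRS of $G\times H_j$, and it projects densely to $H_j$. Consider the conjugation invariant event that $\overline{\pr_G[S_j,S_j]}$ is cocompact in $G$. By Lemma~\ref{L:std}(i), almost surely it occurs for some $j$.

On this event $S_j$ is full. Indeed, let $\chi_1+\chi_2:\overline{\pr_G(S_j)}\times H_j\to\R$ be a continuous homomorphism vanishing on $S_j$. Then $\chi_1$ vanishes on a cocompact subgroup, so $\chi_1=0$. Hence $\chi_2$ vanishes on a dense subgroup, so $\chi_2=0$.

Conditioning on the event and applying Theorem~\ref{T:covol}, we find that almost surely $S_j$ is a lattice in $G\times H_j$ for some $j$. Its intersection with the open subgroup $G\times(V\cap M)$ is then a lattice in that subgroup, and so projects to a lattice in $G$. This intersection is the group \eqref{E:slice}. Hence $\Theta\cap\Gamma$ is a lattice in $G$, and has finite index in $\Gamma$.
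\end{proof}

\subsection{The Amenability Half}

We return to the notation of Section~\ref{S:gap}. Let $\nu$ be the law of an IRS of $L$ for which all the $M_i(S)$ are almost surely cocompact. We use two facts from Biringer--Tamuz \cite{BT17}. First, $L/S$ carries an invariant Radon measure for $\nu$-almost every $S$; this is their Theorem 1.1. Second, a left Haar measure $ds$ on $S$ can be chosen to depend continuously on $S\in\Sub(L)$.

\begin{lemma}\label{L:liouville}
For $\nu$-almost every $S$, every $F\in L^\infty(L/S)$ with $P_iF=F$ for all $i$ is constant.
\end{lemma}

\begin{proof}
Fix $i$. Let $h_1,h_2,\dots\in G_i'$ be independent with law $\mu_i'$, and put $w_n=h_n\cdots h_1$. The map
\[
(S,h_1,h_2,\dots)\mapsto(h_1Sh_1^{-1},h_2,h_3,\dots)
\]
preserves the product measure. By Poincar\'e recurrence, almost every $S$ has the property that, almost surely, a subsequence of $w_nSw_n^{-1}$ converges to $S$. Fix such an $S$, and view $F$ as a right $S$-invariant function on $L$. Since $F=PF$, we may take $F$ to be continuous, and the functions $x\mapsto F(xw)$, $w\in L$, are equicontinuous.

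For $g\in G_i$ the sequence $F(gw_n)$ is a bounded martingale. Let $F_\infty(g)$ be its limit. Orthogonality of the increments gives, for every $r\geq1$,
\[
\sum_n\E\int|F(ghw_n)-F(gw_n)|^2\,d(\mu_i')^{*r}(h)=\sum_n\E\,|F(gw_{n+r})-F(gw_n)|^2\leq r\|F\|_\infty^2 .
\]
The supports of the measures $(\mu_i')^{*r}$ exhaust $G_i'$. Using equicontinuity and a countable dense set of elements $g$, we conclude that almost surely
\[
F(xw_n)\to F_\infty(x_i)\quad\text{locally uniformly in }x\in L .
\]
The function $x\mapsto F(xw_n)$ is right invariant under $w_nSw_n^{-1}$, so the limit is right invariant under $S$. Thus $F_\infty$ descends to the compact space $G_i/M_i(S)$. It also satisfies $P_iF_\infty=F_\infty$, so it is constant.

Taking conditional expectations gives $F(gw_n)=F(w_n)$ almost surely, for all $g\in G_i$ and all $n$. By continuity, $F$ does not depend on the $i$-th coordinate. This holds for each $i$.
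\end{proof}

Consider the symmetric probability measures and the averaging operators
\[
q_n=\prod_i\Big(\frac1n\sum_{j=1}^n\mu_i^{*j}\Big),\qquad E_n=\prod_i\Big(\frac1n\sum_{j=0}^{n-1}P_i^j\Big).
\]
By Lemma~\ref{L:liouville} and Hahn--Banach, $\sum_i(I-P_i)L^1(L/S)$ is dense in the space of functions of mean zero. Consequently, for almost every $S$,
\begin{equation}\label{E:cesaro}
\|E_nf\|_1\to0\qquad\text{for every }f\in L^1(L/S)\text{ of mean zero.}
\end{equation}

\begin{proposition}\label{P:amen}
Let $\xi_{n,S}\in L^2(L/S)$ be the square root of the density of the image of $q_n$ in $L/S$. Then $\int\langle\Delta\xi_{n,S},\xi_{n,S}\rangle\,d\nu(S)\to0$.
\end{proposition}

\begin{proof}
Let $\eta$ be a signed measure on $L$ with a continuous compactly supported density $p$. Write $\|\eta\|_S$ for the total variation of its image in $L/S$, and $\check\eta$ for its image under inversion. We claim that
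\begin{equation}\label{E:inv}
\int\|\eta\|_S\,d\nu(S)=\int\|\check\eta\|_S\,d\nu(S).
\end{equation}
The left side is the maximum of $\iint F\,d\eta\,d\nu$ over all Borel functions $F:\Sub(L)\times L\to[-1,1]$ satisfying $F(S,xs)=F(S,x)$ for $s\in S$. Indeed, by Weil's integration formula the maximum is attained at the sign of $\int_Sp(xs)\,ds$. This class of functions is preserved by the involution $F^*(S,x)=F(xSx^{-1},x^{-1})$. The invariance of $\nu$ gives $\iint F^*\,d\eta\,d\nu=\iint F\,d\check\eta\,d\nu$, and \eqref{E:inv} follows.

Apply \eqref{E:cesaro} to the density of the image of $\mu*\delta_g-\mu$. This shows that $\|q_n*\delta_g-q_n\|_S\to0$ for all $g$ and almost all $S$. Since $|\sqrt a-\sqrt b|^2\leq|a-b|$, we have
\[
2\langle\Delta\xi_{n,S},\xi_{n,S}\rangle=\int\|D_g\xi_{n,S}\|^2\,d\mu(g)\leq\int\|\delta_{g^{-1}}*q_n-q_n\|_S\,d\mu(g).
\]
Integrate over $S$, apply \eqref{E:inv}, and use dominated convergence.
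\end{proof}

\subsection{The Spectral Gap Half}

\begin{proof}[Proof of Theorem~\ref{T:covol}]
Let $\nu$ be the law of the IRS. By Proposition~\ref{P:amen} we may restrict to a subsequence along which $\langle\Delta\xi_{n,S},\xi_{n,S}\rangle\to0$ for almost every $S$. Given $\varepsilon>0$, choose a compact set $\mathcal K\subset\Sub(L)$ consisting of full subgroups, with $\nu(\mathcal K)>1-\varepsilon$. Put
\[
Z_S=\{xS\in L/S:xSx^{-1}\in\mathcal K\},\qquad \beta_n(S)=\int_{Z_S}\xi_{n,S}^2=q_n\{x:xSx^{-1}\in\mathcal K\}.
\]
The invariance of $\nu$ gives $\int\beta_n\,d\nu=\nu(\mathcal K)$. As $0\leq\beta_n\leq1$, Fatou's lemma shows that $\limsup\beta_n(S)>0$ on a set of measure at least $1-\varepsilon$.

Suppose that a typical $S$ in this set had infinite covolume. Then Theorem~\ref{T:gap} would apply along a further subsequence, with $Y_n=L/S$ and $Z_n=Z_S$. But the stabilizers of any points $y_n\in Z_S$ lie in $\mathcal K$, so a subsequence of them converges to a full subgroup. This contradiction shows that $S$ has finite covolume. Since $\varepsilon$ is arbitrary, the proof is complete, and with it the proofs of Theorems~\ref{T:main} and~\ref{T:irs}.
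\end{proof}

\section{Trees, and the Necessity of Compact Generation}\label{S:example}

\begin{proof}[Proof of Corollary~\ref{C:tree}]
Put $G=\Aut(\cT)$. A cocompact abelian subgroup would contain a hyperbolic element and preserve its axis, which is impossible. By Theorem~\ref{T:irs}, it suffices to show that an almost surely non-cocompact IRS $R$ of $G$ almost surely meets $\Lambda$ trivially. Note that this also excludes non-trivial finite stabilizers.

Suppose that some $\lambda\neq e$ lies in $R$ with positive probability. All its conjugates then lie in $R$ with the same probability. If $\lambda$ is not hyperbolic, its fixed set in the geometric realization of $\cT$ is contained in a half-tree. So it has infinitely many conjugates with pairwise disjoint fixed sets. Some two of them lie in $R$ together with positive probability, and their product is hyperbolic. We may therefore assume that $\lambda$ is hyperbolic.

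The conjugacy class of $\lambda$ consists of all hyperbolic elements with the same translation length, and is open. By Fubini, with positive probability $R$ meets this class in a set of positive Haar measure. Then $R$ is open and non-compact. Such a subgroup has finite index in $G$, because every proper open subgroup of the type-preserving subgroup of $G$ is compact \cite[Theorem A]{CDM11}. This is a contradiction.
\end{proof}

The next example is a rooted version of the groups with almost prescribed local action studied by Le Boudec \cite{LB16}.

\begin{proposition}
There are a locally compact group $G$ which is not a compact extension of an abelian group, a cocompact lattice $\Gamma<G$, and a countable dense subgroup $\Lambda<G$ containing and commensurating $\Gamma$, for which condition {\rm(a)} of Theorem~\ref{T:main} holds and {\rm(b)} fails.
\end{proposition}

\begin{proof}
Describe an automorphism $g$ of the rooted $4$-ary tree by its labels $\sigma_g(v)\in\Sym(4)$, which satisfy $\sigma_{gg'}(v)=\sigma_g(g'v)\sigma_{g'}(v)$. Let $A=\Sym(3)$ and let $C$ be generated by a $4$-cycle, so that $\Sym(4)=CA$ and $C\cap A=1$. Consider the following groups of automorphisms:
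\begin{itemize}
\item $G$, those with all but finitely many labels in $A$;
\item $U$, those with all labels in $A$;
\item $\Lambda$, those with only finitely many non-trivial labels;
\item $\Gamma$, the elements of $\Lambda$ with all labels in $C$.
\end{itemize}
Write $U(n)$, $\Lambda(n)$, $\Gamma(n)$ for the finite index subgroups fixing level $n$ pointwise.

Factoring the labels level by level shows that each $g\in G$ is uniquely a product $\gamma u$ with $\gamma\in\Gamma$ and $u\in U$. An element of $\Lambda$ whose non-trivial labels lie at levels less than $n$ normalizes $U(n)$ and $\Gamma(n)$. Hence $G$ has a group topology in which the profinite group $U$ is open. In this topology $\Gamma$ is an infinite cocompact lattice, and $\Lambda$ is dense and commensurates $\Gamma$.

Let $M\lhd G$ be closed and non-trivial, and let $g\in M$ move a vertex $v$, of level $n$. If $a,b\in\Lambda$ are supported below $v$, then $[a,b]=[[a,g],b]\in M$. As $G$ is transitive on levels, $M$ contains the copy of $\Alt(4)$ at every vertex of level at least $n$. In particular $M$ is non-abelian. Since $\Sym(4)=\Alt(4)A$, the group $MU$ contains $\Lambda(n)$, and so has finite index in $G$. Thus $M$ is cocompact. This proves (a), and shows that $G$ is not a compact extension of an abelian group.

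Finally, adding up the parities of the labels on each level defines a homomorphism $\Lambda\to\bigoplus_{n\geq0}\mathbb Z/2$ with infinite kernel. A $4$-cycle is odd, so the restriction to $\Gamma$ is onto. Hence (b) fails.
\end{proof}

\section{Irreducible Lattices and Actions of Products}

\begin{proof}[Proof of Theorem~\ref{T:lattice}]
A continuous homomorphism to $\R$ which vanishes on a lattice is zero. Otherwise it would push the finite measure on the quotient to a finite measure on $\R$ invariant under a non-trivial translation. Hence $\Lambda$ and its finite index subgroups are full.

(i) Write $\Lambda$ as an increasing union of finitely generated subgroups $\Lambda_n$. If $\Lambda$ is not finitely generated, then each $\Lambda_n$ has infinite index, and $Y_n=L/\Lambda_n$ has infinite invariant measure. Let $\Omega$ be a Borel fundamental domain for $L/\Lambda$, normalized to have measure $1$, and let $\xi_n$ be the indicator function of its image in $Y_n$. For $g\in L$, the quantity $\|D_g\xi_n\|^2$ is twice the measure of $\{x\in\Omega:gx\notin\Omega\Lambda_n\}$, which tends to $0$. By dominated convergence, $\langle\Delta\xi_n,\xi_n\rangle\to0$.

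Let $Z_n\subset Y_n$ be the image of a fixed compact subset of $\Omega$ of positive measure. For any points $y_n=x_n\Lambda_n\in Z_n$, with $x_n$ in that compact set, we have $x_n\to x$ along a subsequence. Along it, the stabilizers $x_n\Lambda_nx_n^{-1}$ approximate the full subgroup $x\Lambda x^{-1}$. This contradicts Theorem~\ref{T:gap}.

(ii) If $N\lhd\Lambda$ is full, apply Theorem~\ref{T:covol} to the IRS $xNx^{-1}$, where $x\Lambda$ is a random point of $L/\Lambda$. It follows that $N$ is a lattice, so it has finite index in $\Lambda$. The converse was noted above.

(iii) The discrete group $\Lambda\cap G_2$ is normalized by $\pr_2(\Lambda)$, hence by $G_2$. If it were non-trivial, it would be cocompact in $G_2$. Then $\pr_1(\Lambda)$ would be discrete, and so would $G_1$. Thus $\pr_1$ is injective on $\Lambda$, and likewise so is $\pr_2$.

For a non-trivial $N\lhd\Lambda$, both $M_i(N)$ are therefore cocompact. The group $M_1(N)$ is not abelian, so $[N,N]$ is non-trivial and $M_1([N,N])$ is cocompact as well. As in the proof of Proposition~\ref{P:red}, it follows that $N$ is full. Now apply (ii).
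\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:SZ}]
Let $L$ act on $(X,m)$. The stabilizers $L_x$ form an IRS. The map $x\mapsto M_i(L_x)$ is invariant under $G_j$ for $j\neq i$, so it is almost everywhere constant. Its value is a closed normal subgroup of $G_i$, hence is trivial or equal to $G_i$.

Suppose that this value is trivial for some $i$. Then $G_i$ centralizes $L_x$, so by ergodicity $L_x$ is almost everywhere equal to a fixed normal subgroup of $L$. If that subgroup is trivial, the action is essentially free. Otherwise it contains a factor. This factor acts both trivially and ergodically, so $m$ is a point mass.

In the remaining case all the projections are dense. A non-abelian topologically simple group has no non-zero continuous homomorphism to $\R$, so $L_x$ is full. By Theorem~\ref{T:covol}, almost every orbit $Lx$ carries an invariant probability measure $m_x$.

By \eqref{E:cesaro}, $q_n*\delta_x\to m_x$ in total variation for almost every $x$. On the other hand, for a Borel set $B\subset X$, the mean ergodic theorem shows that the function $x\mapsto(q_n*\delta_x)(B)=E_nP\mathbf 1_B(x)$ converges to $m(B)$ in $L^2(m)$. Hence $m_x(B)=m(B)$ for almost every $x$. Letting $B$ run through a countable generating algebra, we get $m=m_x$ for almost every $x$. The action is therefore essentially transitive.
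\end{proof}

\end{document}
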